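\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\def\nat{{\mathbb N}}
\def\zat{{\mathbb Z}}
\def\U{{\mathcal U}}
\def\V{{\mathcal V}}
\def\bt{{\mathbf t}}
\def\Gtr{\Gamma_{\mathrm{tr}}}
\def\Gco{\Gamma_{\mathrm{co}}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\HJ}{HJ}

\begin{document}
\title[Unrestricted substitution]{Ramsey theory for words over an infinite alphabet with unrestricted substitution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the partition theorems of Carlson and Farmaki for words over an infinite alphabet, dominated by a sequence $\vec k=(k_n)$, the $n$-th word of a homogeneous sequence may receive only the first $k_n$ letters. We remove this restriction for slowly growing unbounded $\vec k$, for partitions of words and for analytic partitions of infinite sequences of words. The growth rate at which the removal becomes impossible is determined up to a factor $1+o(1)$: it is the inverse of the Hales--Jewett function. For a larger class of substitutions the threshold is found exactly. We also prove the lower bound $\HJ(k,2)\ge\exp\exp(c\sqrt{k/\log k})$ for the Hales--Jewett numbers, which places the threshold below $(\log\log n)^{2+\varepsilon}$.
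\end{abstract}

\maketitle

\section*{Introduction}

Write $[k]=\{1,\dots,k\}$. By the theorem of Hales and Jewett \cite{HaJ} there is a least $n=\HJ(k,r)$ such that every $r$-coloring of $[k]^n$ is constant on a combinatorial line, that is, on the $k$ substitution instances of some variable word. Infinitary forms of this theorem for a finite alphabet are due to Carlson--Simpson \cite{CS}, Carlson \cite{C}, Furstenberg--Katznelson \cite{FuK} and, for located words, Bergelson--Blass--Hindman \cite{BBH}.

Carlson \cite[Theorem 15]{C} and Farmaki \cite{F} extended the theory to an infinite alphabet. In the setting of \cite{F} the alphabet is $\Sigma=\nat$ and the letter at position $n$ is at most $k_n$. The map $T_p$ replaces the variable at each position $n$ by $\min\{p,k_n\}$, and $T_0$ is the identity. Farmaki's partition theorem \cite[Theorem 1.1]{F} says that for any finite coloring of the located words there are variable words $w_1<w_2<\cdots$ such that, among the words
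\begin{equation}\label{eq:span}
T_{p_1}(w_{n_1})\star\dots\star T_{p_\lambda}(w_{n_\lambda}),\qquad n_1<\dots<n_\lambda,
\end{equation}
with $0\le p_i\le k_{n_i}$, all the constant ones have one color and all the variable ones have one color. Farmaki and Koutsogiannis \cite{FK} allowed two-sided words and arbitrary finite sets of substitutions. Ramsey spaces and combinatorial proofs for increasing unions of finite alphabets are given in \cite{T} and \cite{K}, and actions of finite monoids are treated in \cite{So} and \cite{AC}.

In each of these results the substitutions allowed in $w_n$ form a finite set fixed in advance. But $w_n$ usually lies far out, where many more letters are available, and it has only finitely many instances $T_p(w_n)$. So one may ask for all of them. We call the statement above, with \textbf{no bound} on $p_1,\dots,p_\lambda\in\nat\cup\{0\}$, the \emph{unrestricted partition theorem} for $\vec k$. For $r\ge2$ put $h_r(n)=\max\{K:\HJ(K,r)\le n\}$.

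\begin{main}
Let $\vec k$ be a nondecreasing sequence with $k_1\ge 2$.
\begin{itemize}
\item[(i)] The unrestricted partition theorem holds if for every $r\ge 2$ there is an $n$ with $k_n\le h_r(n)$.
\item[(ii)] It fails if $k_n\ge(1+\delta)h_r(n)$ for some $r\ge2$, some $\delta>0$ and all large $n$.
\item[(iii)] We have $h_2(n)=O\big((\log\log n)^2\log\log\log n\big)$. So the theorem already fails if $k_n\ge(\log\log n)^{2+\varepsilon}$ for some $\varepsilon>0$ and all large $n$.
\end{itemize}
\end{main}

By Shelah's primitive recursive bound \cite{Sh}, part (i) applies to sequences of inverse Ackermann growth. In more detail, we obtain the following.

(a) A partition theorem for an arbitrary set of substitutions, which holds exactly when single monochromatic lines can be found arbitrarily far out (Theorem~\ref{thm:partition}). It yields a Carlson--Simpson theorem for trees with unbounded branching (Corollary~\ref{cor:CS}).

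(b) The threshold for the maps $T_p$ (Theorem~\ref{thm:tr}), and a necessary and sufficient condition for the larger class of all substitutions that agree on positions with the same alphabet (Theorem~\ref{thm:co}). For \emph{every} $\vec k$ we get a strengthening of \cite[Theorem 1.1]{F} in which the bound on $p_i$ depends on the position of the word (Corollary~\ref{cor:every}).

(c) The bound $\HJ(k,2)\ge\exp\exp(c\sqrt{k/\log k})$ (Theorem~\ref{thm:HJ}). The best earlier asymptotic bounds that we know come from van der Waerden numbers. These were shown to be superexponential by Fox and Hunter \cite{FH} for three colors, and the preprint \cite{O} gives $k^{ck}$ for two colors.

(d) Unrestricted partition theorems for analytic families of infinite sequences of words (Theorem~\ref{thm:analytic}) and of elements of a semigroup (Theorem~\ref{thm:semigroup}). The latter strengthens \cite[Theorem 3.18]{F}.

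Several of the ideas have earlier sources. For constant words, the passage from a one-step Ramsey property to an infinitary one is the scheme of Ros{\l}anowski and Shelah \cite{RS}. To handle variable words we run the minimal idempotent argument of \cite{C,FuK,BBH,F} inside a smaller semigroup. In (c) we use level sets and second differences, as Behrend \cite{Be} does. The principle that about $\log m$ directions can control $m$ coordinates comes from multiparty communication complexity \cite{G,BGKL}, and was applied to corners over $\mathbb F_2^m$ in \cite{ACFN}; see \cite{Shr} for the link with the Hales--Jewett theorem. We obtain a version of this principle over the integers by means of Riesz products.

We do not decide the borderline between (i) and (ii) in terms of $h_r$. Remark~\ref{rem:gap} shows that it is tied to inequalities between finite Hales--Jewett numbers.

\section{Partition theorems for $\omega$-located words with unrestricted substitution}

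In this section we reduce the partition theorem for any set of substitutions to a statement about one variable word.

Let $\Sigma=\nat$, let $\vec k=(k_n)_{n\in\nat}$ be any sequence in $\nat$, and let $\upsilon$ be a variable. An \emph{$\omega$-located word}, or simply a \emph{word}, is a function $w$ on a nonempty finite set $\dom(w)\subseteq\nat$ with $w(n)\in[k_n]\cup\{\upsilon\}$. Put $H(w)=\{n:w(n)=\upsilon\}$. The word is \emph{variable} if $H(w)\ne\emptyset$ and \emph{constant} otherwise. We write $Y=L(\Sigma,\vec k)$ for the set of constant words, $Z=L(\Sigma,\vec k;\upsilon)$ for the set of variable words, and
\[
X=Y\cup Z,\qquad X_m=\{w\in X:\min\dom(w)>m\}.
\]
The relation $w<u$ means $\max\dom(w)<\min\dom(u)$, and in that case $w\star u$ is the union of $w$ and $u$. A sequence of words is \emph{orderly} if it is increasing for $<$. We denote by $\bar w$ the extension of $w$ to $\nat$ by the letter $1$.

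A \emph{substitution} is an element $\gamma$ of $\prod_n[k_n]$. The word $T_\gamma(w)$ is obtained from $w$ by writing $\gamma(n)$ at each $n\in H(w)$. Thus $T_p=T_{\tau_p}$, where $\tau_p(n)=\min\{p,k_n\}$. Throughout, $\Gamma$ is a nonempty set of substitutions, and
\[
\Gamma(w)=\{T_\gamma(w):\gamma\in\Gamma\}.
\]
This set is finite, and $\Gamma(w\star u)\subseteq\Gamma(w)\star\Gamma(u)$. Our main examples are the \emph{truncated} and the \emph{coherent} substitutions,
\[
\Gtr=\{\tau_p:p\in\nat\}\ \subseteq\ \Gco=\{\gamma:\gamma(m)=\gamma(n)\text{ whenever }k_m=k_n\}.
\]

For an orderly sequence $\vec w=(w_n)_{n\in\nat}$ in $Z$, consider all the words
\[
u_1\star\dots\star u_\lambda,\qquad n_1<\dots<n_\lambda,\quad u_i\in\{w_{n_i}\}\cup\Gamma(w_{n_i}).
\]
The constant ones form the set $E_\Gamma(\vec w)$ and the variable ones form the set $EV_\Gamma(\vec w)$. For $\Gamma=\Gtr$ these are the words \eqref{eq:span} with no bound on the $p_i$.

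\begin{defn}
The set $\Gamma$ is \emph{admissible} if for every finite coloring of $Y$ and every $m$ there is $w\in Z\cap X_m$ such that $\Gamma(w)$ is monochromatic.
\end{defn}

\begin{thm}[\textsf{Partition theorem for a set of substitutions}]\label{thm:partition}
The following are equivalent.
\begin{itemize}
\item[(i)] $\Gamma$ is admissible.
\item[(ii)] Whenever $Z=A_1\cup\dots\cup A_r$ and $Y=C_1\cup\dots\cup C_s$, there are an orderly sequence $\vec w$ in $Z$ and indices $i_0,j_0$ with $EV_\Gamma(\vec w)\subseteq A_{i_0}$ and $E_\Gamma(\vec w)\subseteq C_{j_0}$.
\end{itemize}
\end{thm}

\subsection*{Ultrafilters on located words}
We recall some standard facts; see \cite{FuK}, \cite{BBH} and \cite[Section 1]{F}. Let $\theta X$ be the compact space of ultrafilters on $X$ that contain every $X_m$. Put $u^{-1}A=\{z:u<z,\ u\star z\in A\}$ and define
\[
A\in\mu_1\star\mu_2\iff\{u:u^{-1}A\in\mu_2\}\in\mu_1 .
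\]
This is an associative operation on $\theta X$, continuous in $\mu_1$. The members of $\theta X$ containing $Y$ form a nonempty closed subsemigroup $\theta Y$, and those containing $Z$ form a two-sided ideal $\theta Z$. Each $T_\gamma$ preserves domains and $\star$, so it induces a homomorphism $\theta X\to\theta Y$ that fixes $\theta Y$ pointwise.

Idempotents are ordered by $\mu\le\nu$ if $\mu\star\nu=\nu\star\mu=\mu$. A nonempty closed subsemigroup $S$ of $\theta X$ contains an idempotent. Below each of its idempotents lies a minimal idempotent of $S$, and the minimal idempotents belong to every nonempty two-sided ideal of $S$.

\begin{prop}\label{prop:pair}
If $\Gamma$ is admissible, there are idempotents $\nu\in\theta Y$ and $\mu\in\theta Z$ with $\mu\le\nu$ such that
\[
\{w:(\Gamma\cup F)(w)\subseteq C\}\in\mu
\]
for every $C\in\nu$ and every finite set $F$ of substitutions. In particular, $\Gamma\cup F$ is admissible.
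\end{prop}

\begin{proof}
Fix $\gamma_0\in\Gamma$. For a finite coloring $c$ of $Y$ let $M_c$ be the set of $w\in X$ such that $c$ is constant on $\Gamma(w)$. Put
\[
S=\{\mu\in\theta X: M_c\in\mu\text{ for every finite coloring }c\text{ of }Y\}.
\]
The set $S$ is closed, and it contains $\theta Y$ because $Y\subseteq M_c$. Finitely many colorings have a common refinement, so by admissibility the sets $M_c\cap Z\cap X_m$ have the finite intersection property. Hence $S\cap\theta Z\ne\emptyset$.

\noindent{\bf Claim.} $S$ is a subsemigroup of $\theta X$.

Let $\mu_1,\mu_2\in S$ and let $c$ be given. For $y\in Y$ define a coloring $c_y$ of $Y$ by $c_y(z)=c(y\star z)$ if $y<z$, with a fixed color otherwise. Let $c'(y)$ be the value of $c_y(T_{\gamma_0}(z))$ for $\mu_2$-almost all $z$. Take $w\in M_{c'}$. Since $\Gamma(w)$ is finite, $\mu_2$-almost all $z$ satisfy
\[
w<z,\qquad z\in M_{c_y}\ \text{ and }\ c_y(T_{\gamma_0}(z))=c'(y)\quad\text{for all }y\in\Gamma(w).
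\]
For such $z$ the coloring $c$ is constant on $\Gamma(w)\star\Gamma(z)$, so $w\star z\in M_c$. Thus $w^{-1}M_c\in\mu_2$ for all $w\in M_{c'}$. As $M_{c'}\in\mu_1$, we get $M_c\in\mu_1\star\mu_2$, which proves the claim.

Choose a minimal idempotent $\nu$ of $\theta Y$ and a minimal idempotent $\mu\le\nu$ of $S$. Then $\mu$ lies in the ideal $S\cap\theta Z$. For every substitution $\gamma$, the ultrafilter $T_\gamma(\mu)$ is an idempotent of $\theta Y$ below $T_\gamma(\nu)=\nu$, so it equals $\nu$. Given $C\in\nu$, let $c$ be its indicator function on $Y$. Then $\mu$-almost all $w$ lie in $M_c$ and satisfy $T_\gamma(w)\in C$ for all $\gamma\in F\cup\{\gamma_0\}$. For these $w$ we have $(\Gamma\cup F)(w)\subseteq C$. The last assertion follows by taking for $C$ a color class.
\end{proof}

For admissible $\Gamma$ fix such $\mu$ and $\nu$, and call $A\subseteq X$ \emph{large} if it belongs to both. The next lemma is stated in the form that Section~\ref{sec:inf} needs.

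\begin{lem}\label{lem:build}
Let a large set $A_\bt$ be given for every finite orderly sequence $\bt$ in $X$, including the empty one. Then there is an orderly sequence $\vec w$ in $Z$ such that every orderly sequence $(z_1,\dots,z_{i+1})$, $i\ge0$, in $E_\Gamma(\vec w)\cup EV_\Gamma(\vec w)$ satisfies $z_{i+1}\in A_{(z_1,\dots,z_i)}$.
\end{lem}

\begin{proof}
Each product of two of $\mu,\nu$ is again $\mu$ or $\nu$. So if $B$ is large, then $B'=\{u\in B:u^{-1}B\text{ is large}\}$ is large. Start with $B_1=A_\emptyset$. Given a large set $B_n$, use Proposition~\ref{prop:pair} to choose $w_n\in Z$ with $P_n:=\{w_n\}\cup\Gamma(w_n)\subseteq B_n'$, and put
\[
B_{n+1}=B_n\cap\bigcap_{u\in P_n}u^{-1}B_n\cap\bigcap_{\bt}A_\bt .
\]
Here $\bt$ runs over the finitely many orderly sequences whose words have domains in $[\max\dom(w_n)]$. The set $B_{n+1}$ is large, and all its members lie beyond $w_n$.

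Induction on $\lambda$ gives $u_1\star\dots\star u_\lambda\in B_{n_1}$ whenever $n_1<\dots<n_\lambda$ and $u_j\in P_{n_j}$, because $u_2\star\dots\star u_\lambda\in B_{n_2}\subseteq u_1^{-1}B_{n_1}$. If the first factor of $z_{i+1}$ lies in $P_n$, then $z_1,\dots,z_i$ are built from $P_1,\dots,P_{n-1}$. Hence $z_{i+1}\in B_n\subseteq A_{(z_1,\dots,z_i)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partition}]
Assume (i). Choose $A_{i_0}\in\mu$ and $C_{j_0}\in\nu$, and apply Lemma~\ref{lem:build} with every $A_\bt$ equal to $A_{i_0}\cup C_{j_0}$. This gives (ii). Conversely, under (ii) every $\Gamma(w_n)$ is monochromatic, and $w_n\in X_m$ for $n>m$.
\end{proof}

\begin{cor}[\textsf{Carlson--Simpson theorem with unbounded branching}]\label{cor:CS}
Let $\Gamma$ be admissible and let the tree $\bigcup_{l\ge0}\prod_{n\le l}[k_n]$ be finitely colored. There are a constant word $u_0$ and variable words $u_1,u_2,\dots$, each of the latter beginning with $\upsilon$, whose domains partition $\nat$ into consecutive intervals, such that all the words
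\[
u_0\star T_{\gamma_1}(u_1)\star\dots\star T_{\gamma_n}(u_n),\qquad n\ge0,\quad\gamma_1,\dots,\gamma_n\in\Gamma,
\]
have the same color.
\end{cor}

\begin{proof}
Give $w\in Z$ the color of the part of $\bar w$ that precedes the first variable. Take $\vec w$ in $Z\cap X_1$ with $EV_\Gamma(\vec w)$ monochromatic. Extend $\bigcup_nw_n$ to $\nat$ by the letter $1$, and cut it just before each position $\min H(w_n)$ to obtain $u_0,u_1,\dots$. The displayed word is the one whose color was given to $T_{\gamma_1}(w_1)\star\dots\star T_{\gamma_n}(w_n)\star w_{n+1}$.
\end{proof}

\section{The threshold for the dominating sequence}

We now determine how slowly $\vec k$ must grow for $\Gco$ and $\Gtr$ to be admissible. No monotonicity is assumed. Put
\[
I_K=\{n:k_n=K\},\qquad N(K)=|\{n:k_n\le K\}|,
\]
where infinite values are allowed. Recall that $\HJ(K,r)$ is nondecreasing in both arguments. A coloring of a cube is \emph{line-free} if no combinatorial line is monochromatic.

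\begin{thm}[\textsf{Exact threshold for coherent substitutions}]\label{thm:co}
Let $k_n\ge2$ for all $n$. Then $\Gco$ is admissible if and only if for every $r$ there is $K\ge2$ with $|I_K|\ge\HJ(K,r)$.
\end{thm}

\begin{thm}[\textsf{Threshold for truncated substitutions}]\label{thm:tr}
\leavevmode
\begin{itemize}
\item[(i)] If for every $r$ there is $K\ge2$ with $N(K)\ge\HJ(K,r)$, then $\Gtr$ is admissible.
\item[(ii)] Suppose that $N(K)<\HJ(\lceil(1-\varepsilon)K\rceil,r)$ for some $r$, some $\varepsilon\in(0,1)$ and all large $K$. Then $\Gtr$ is not admissible. In fact, for some $m$ and some finite coloring of $Y$, none of the sets
\[
\{T_p(w):1\le p\le k_n\text{ for all }n\in H(w)\},\qquad w\in Z\cap X_m,
\]
is monochromatic.
\end{itemize}
\end{thm}

The last assertion shows that the failure in (ii) is not caused by the truncation in the definition of $T_p$. Both positive statements come from the following lemma.

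\begin{lem}\label{lem:suff}
Suppose that for every $r$ there are $K\ge2$ and a finite set $I\subseteq\nat$ such that $|I|\ge\HJ(K,r)$ and the members of $\Gamma$ have at most $K$ distinct restrictions to $I$. Then $\Gamma$ is admissible.
\end{lem}

\begin{proof}
If $c$ is a line-free $r$-coloring of $[K]^n$, color $(x,x')\in[K]^n\times[K]^m$ by $c(x)$ together with the number of ones in $x'$. This coloring is line-free, so
\[
\HJ(K,(m+1)r)\ge\HJ(K,r)+m.
\]
Given $m$ and an $r$-coloring of $Y$, apply the hypothesis with $(m+1)r$. The set $I'=I\setminus[m]$ has at least $\HJ(K,r)$ elements. Let $\gamma_1,\dots,\gamma_K\in\Gamma$ represent all the restrictions to $I'$. Give $x\in[K]^{I'}$ the color of the word $n\mapsto\gamma_{x(n)}(n)$ with domain $I'$. This map sends a monochromatic line onto a monochromatic set $\Gamma(w)$, where $w\in Z$ has domain $I'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:co}]
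For sufficiency, apply Lemma~\ref{lem:suff} to finite subsets of the sets $I_K$.

Conversely, suppose that $|I_K|<\HJ(K,r)$ for all $K\ge2$. Choose line-free colorings $c_K:[K]^{I_K}\to\zat_r$ with $c_K(1,\dots,1)=0$, and color $y\in Y$ by $\sum_Kc_K(\bar y|_{I_K})$. For $w\in Z$ pick $K$ with $H(w)\cap I_K\ne\emptyset$. Substitute $p\in[K]$ on $I_K$ and $1$ elsewhere. As $p$ varies, the $K$-th term of the sum is not constant and all other terms are. So $\Gco(w)$ is not monochromatic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tr}]
For (i), apply Lemma~\ref{lem:suff} to finite subsets of $\{n:k_n\le K\}$.

In (ii) the terms of a sum as above could cancel, so we make them depend on disjoint sets of letters. The hypothesis implies $k_n\to\infty$. Choose $\rho>1$ and $q\in\nat$ with $\rho^{-1}-\rho^{-q}>1-\varepsilon$, and put
\[
K_j=\lfloor\rho^j\rfloor,\qquad J_j=\{n:K_{j-1}<k_n\le K_j\},\qquad S_j=\{K_{j-q}+1,\dots,K_{j-1}\}.
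\]
There is $j_0>q$ such that for $j\ge j_0$ we have $|S_j|\ge\lceil(1-\varepsilon)K_j\rceil$ and
\[
|J_j|\le N(K_j)<\HJ(|S_j|,r).
\]
For these $j$ take a line-free coloring $c_j:S_j^{J_j}\to\zat_r$. Extend it to $\nat^{J_j}$ by first replacing every letter outside $S_j$ with $\min S_j$. After subtracting a constant we may assume $c_j(1,\dots,1)=0$. Color $y\in Y$ by the vector
\[
\Big(\sum_{j\ge j_0,\ j\equiv i\ (\mathrm{mod}\ q)}c_j(\bar y|_{J_j})\Big)_{i\in\zat_q}\in\zat_r^{\,q}.
\]

Choose $m$ with $k_n>K_{j_0-1}$ for $n>m$, and let $w\in Z\cap X_m$. Let $j\ge j_0$ be least with $H(w)\cap J_j\ne\emptyset$. Every $p\in S_j$ satisfies $p<k_n$ for all $n\in H(w)$. Let $p$ run through $S_j$, and look at the coordinate $i\equiv j$ of the color of $T_p(w)$. The terms with index $j'<j$ are constant, since $J_{j'}$ misses $H(w)$. The terms with index $j'\ge j+q$ are constant, since $S_j\cap S_{j'}=\emptyset$. The term with index $j$ is $c_j$ along a combinatorial line of $S_j^{J_j}$, so it is not constant. Hence the color is not constant.
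\end{proof}

\begin{proof}[Proof of the Main Theorem, parts {\rm(i)} and {\rm(ii)}]
By Theorem~\ref{thm:partition} we have to decide whether $\Gtr$ is admissible. If $k_n\le h_r(n)$, then $N(k_n)\ge n\ge\HJ(k_n,r)$. So (i) follows from Theorem~\ref{thm:tr}(i).

In (ii) we have $k_n\to\infty$, since $h_r(n)\to\infty$. Fix $0<\varepsilon<\delta/(1+\delta)$. For large $K$ the number $n=N(K)$ is finite and large, and $k_n\le K$. Hence $h_r(n)\le K/(1+\delta)<(1-\varepsilon)K$. This gives $N(K)<\HJ(\lceil(1-\varepsilon)K\rceil,r)$, and Theorem~\ref{thm:tr}(ii) applies.
\end{proof}

\begin{cor}\label{cor:every}
Let $\vec k$ be arbitrary, and let $(l_n)$ be an unbounded sequence satisfying the hypotheses of part {\rm(i)} of the Main Theorem. Then Farmaki's partition theorem holds for the words \eqref{eq:span} with
\[
0\le p_i\le l_{\min H(w_{n_i})},
\]
and the words can be chosen so that $l_{\min H(w_n)}\ge k_n$ for all $n$.
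\end{cor}

\begin{proof}
Let $\Gamma$ consist of the substitutions $n\mapsto\min\{p,l_n,k_n\}$, $p\in\nat$. They have at most $l_n$ restrictions to $[n]$, so $\Gamma$ is admissible by Lemma~\ref{lem:suff}. Also $T_p(w)\in\Gamma(w)$ for $1\le p\le l_{\min H(w)}$. Apply Theorem~\ref{thm:partition} and pass to a subsequence.
\end{proof}

\begin{remark}\label{rem:gap}
Suppose that for every $r$ there is $R$ with $\HJ(2K,r)\le\HJ(K,R)$ for all $K\ge2$. Then the condition in Theorem~\ref{thm:tr}(i) is also necessary, by part (ii) with $\varepsilon=1/2$.

Conversely, if that condition is necessary, then for every $r$ there is $R$ with $\HJ(K+1,r)\le\HJ(K,R)$ for all $K\ge2$. Indeed, otherwise there are $r$ and strictly increasing sequences $K_j$, $R_j$, $n_j$ with
\[
n_j=\HJ(K_j,R_j)<\HJ(K_j+1,r).
\]
Put $n_0=0$ and $k_n=K_j+1$ for $n_{j-1}<n\le n_j$. Then $N(K)<\HJ(K,r)$ for all $K$. But $\{\tau_p:p\ge2\}$ has $K_j$ restrictions to $[n_j]$, so it is admissible by Lemma~\ref{lem:suff}. By Proposition~\ref{prop:pair}, $\Gtr$ is admissible too.

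We do not know whether either of these two inequalities holds.
\end{remark}

\section{A doubly exponential lower bound for the Hales--Jewett numbers}

This section gives an explicit bound for the threshold. It is independent of the previous ones. Logarithms are natural.

\begin{thm}[\textsf{Lower bound for the Hales--Jewett numbers}]\label{thm:HJ}
There is an absolute constant $c>0$ such that, for all large $k$,
\[
\HJ(k,2)\ge\exp\exp\big(c\sqrt{k/\log k}\,\big).
\]
\end{thm}

We first construct a coloring with many colors that is far from constant on every line, and then trade colors for letters. Let $e_1,\dots,e_t$ be the unit vectors of $\zat^t$.

\begin{lem}\label{lem:riesz}
Let $\eta=10^{-4}$, let $t$ be sufficiently large, and put $Q=\lfloor \exp(\eta t)\rfloor$. There is a coloring of $\zat^t$ with at most $125^t$ colors such that, for every $x\in\zat^t$ and every integer $1\le d\le2^{Q/2}$, at least $\eta t$ of the triples
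\[
\{x-de_j,\ x,\ x+de_j\},\qquad j\in[t],
\]
are not monochromatic.
\end{lem}

\begin{proof}
Let $\Theta\subseteq\mathbb R/\zat$ be the set of fractions $a/q$, where $q\le Q$ is an odd prime and $0<a<q$. Then $|\Theta|\le Q^2$. For $|y|\le\frac12$ define
\[
G_y(x)=\sum_{\xi\in\Theta}\ \prod_{j=1}^t\big(1+y\cos(2\pi\xi x_j)\big).
\]
Color $x$ by the three integers $\lfloor3^tG_y(x)\rfloor$ for $y\in\{\frac12,\frac1{100},-\frac1{100}\}$. Since $0<3^tG_y\le Q^2(9/2)^t<5^t$, there are at most $125^t$ colors.

Fix $x$ and $d$, and let $\Theta_d=\{a/q\in\Theta:q\nmid d\}$. By Chebyshev's estimate, the product of the odd primes up to $Q$ exceeds $2^{Q/2}$ for large $Q$. So $\Theta_d$ is nonempty. It is also closed under doubling. The weight $\psi_\xi=4\sin^2(\pi\xi d)$ vanishes on $\Theta\setminus\Theta_d$, and
\[
4Q^{-2}\le\psi_\xi\le4\qquad(\xi\in\Theta_d).
\]
From now on $\xi$ ranges over $\Theta_d$. For a value of $y$ to be chosen, put
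\[
c_{\xi j}=\cos(2\pi\xi x_j),\quad W_\xi=\prod_{j}(1+yc_{\xi j}),\quad M=\sum_\xi\psi_\xi W_\xi,\quad \omega_\xi=\frac{\psi_\xi W_\xi}{M}.
\]
The $\omega_\xi$ form a probability vector. Let $f(u)=u/(1+u)$. The identity $2\cos\alpha-\cos(\alpha+\beta)-\cos(\alpha-\beta)=4\sin^2(\beta/2)\cos\alpha$ gives
\begin{equation}\label{eq:second}
2G_y(x)-G_y(x+de_j)-G_y(x-de_j)=Mb_j,\qquad b_j:=\sum_\xi\omega_\xi f(yc_{\xi j}).
\end{equation}
For $|u|\le\frac12$ we have $|f(u)|\le1$ and
\begin{equation}\label{eq:elem}
\log(1+u)-2u^2\le f(u)\le u-\tfrac23u^2,\qquad \log(1+u)\ge u-u^2 .
\end{equation}

\noindent{\bf Claim.} For one of the three values of $y$, the mean $b=\frac1t\sum_jb_j$ satisfies $|b|\ge2\eta$.

Put $a_\xi=\frac1t\sum_jc_{\xi j}$.

\noindent{\bf Case 1.} $|a_\xi|\le\frac1{10}$ for all $\xi\in\Theta_d$. Since $2\xi\in\Theta_d$, we have $\frac1t\sum_jc_{\xi j}^2=\frac12(1+a_{2\xi})\ge\frac9{20}$. Take $y=\frac12$. By \eqref{eq:elem}, for every $\xi$,
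\[
\frac1t\sum_jf(yc_{\xi j})\le\frac1{20}-\frac23\cdot\frac14\cdot\frac9{20}=-\frac1{40}.
\]
Hence $b\le-\frac1{40}$.

\noindent{\bf Case 2.} $|a_\zeta|>\frac1{10}$ for some $\zeta\in\Theta_d$. Take $y=\pm\frac1{100}$ with the sign of $a_\zeta$, so that $y^2=\eta$. By \eqref{eq:elem},
\[
\tfrac1t\log W_\zeta\ge ya_\zeta-\eta\ge9\eta .
\]
Jensen's inequality and the bound $M\ge\psi_\zeta W_\zeta$ give
\[
\sum_\xi\omega_\xi\log\frac1{W_\xi}\le\log\sum_\xi\frac{\omega_\xi}{W_\xi}=\log\frac{\sum_\xi\psi_\xi}{M}\le\log\frac{Q^4}{W_\zeta}\le-5\eta t .
\]
Using \eqref{eq:elem} again, we get $b\ge\frac1t\sum_\xi\omega_\xi\log W_\xi-2\eta\ge3\eta$. This proves the claim.

Take $y$ as in the claim. Since $|b_j|\le1$, at least $\eta t$ indices $j$ have $|b_j|\ge\eta$. For each of them
\[
M|b_j|\ge4\eta Q^{-2}2^{-t}\ge2\cdot3^{-t},
\]
as $t$ is large. If the $j$-th triple were monochromatic, the left side of \eqref{eq:second} would be less than $2\cdot3^{-t}$ in absolute value.
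\end{proof}

\begin{lem}\label{lem:reduce}
Let $A$ be a finite alphabet and $0<\delta<1$. Let $\chi:A^n\to[R]$ take each value at most $(1-\delta)|A|$ times on every combinatorial line. Let $k\ge2$ and $m=\lceil\delta^{-1}\log(2k)\rceil$. If $R^{|A|m}(3/4)^{k-1}<1$, then $\HJ(k,2)>n$.
\end{lem}

\begin{proof}
Call $g=(g_1,\dots,g_m)$ a \emph{pattern} if each $g_l:A\to[R]$ has all its fibers of size at most $(1-\delta)|A|$. There are at most $R^{|A|m}$ patterns, and each acts coordinatewise as a map $A^m\to[R]^m$. Choose $a^1,\dots,a^k\in A^m$ and $\Phi:[R]^m\to\{0,1\}$ uniformly and independently at random.

Fix a pattern $g$, and reveal the pairs $(g(a^p),\Phi(g(a^p)))$ for $p=1,\dots,k$ in turn. Given the earlier pairs, the probability that $g(a^p)$ has appeared before is at most $k(1-\delta)^m\le\frac12$. If it has not, $\Phi(g(a^p))$ is a fresh random bit. So all $k$ bits agree with probability at most $(3/4)^{k-1}$. By the union bound we can fix $a^1,\dots,a^k$ and $\Phi$ so that $p\mapsto\Phi(g(a^p))$ is nonconstant for every pattern $g$.

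Let $\pi_l$ act on words over $[k]\cup\{\upsilon\}$ by replacing each letter $p$ with $a^p_l\in A$ and keeping $\upsilon$. Color $x\in[k]^n$ by $\Phi(\chi(\pi_1x),\dots,\chi(\pi_mx))$. For a variable word $w$ of length $n$, let $g_l(a)$ be the $\chi$-color of $\pi_lw$ with $a$ substituted for $\upsilon$. Then $g$ is a pattern, and the $p$-th instance of $w$ has color $\Phi(g(a^p))$. So our $2$-coloring is line-free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HJ}]
Take $t$ and $Q$ as in Lemma~\ref{lem:riesz}, and put $n=\lfloor2^{Q/2}\rfloor$ and $A=[t]\times\{-1,0,1\}$. Attach the vector $\sigma e_j$ to the letter $(j,\sigma)$, and give a word in $A^n$ the color of the sum of its vectors. On a line with $d$ variable positions these sums are $x+\sigma de_j$ for a fixed $x$. By Lemma~\ref{lem:riesz}, each color is missed by at least $\eta t$ of the $3t$ points of the line.

So Lemma~\ref{lem:reduce} applies with $\delta=\eta/3$ and $R=125^t$, and here $R^{|A|m}=\exp(O(t^2\log k))$. Its numerical condition holds for $t=\lfloor c_1\sqrt{k/\log k}\rfloor$, where $c_1>0$ is a small absolute constant and $k$ is large. Therefore $\log\log\HJ(k,2)\ge\eta t-O(1)$.
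\end{proof}

\begin{proof}[Proof of the Main Theorem, part {\rm(iii)}]
For large $n$, Theorem~\ref{thm:HJ} shows that $K=h_2(n)$ satisfies $K/\log K\le c^{-2}(\log\log n)^2$. This gives the estimate, and the last assertion follows from part (ii).
\end{proof}

\section{Partition theorems for infinite sequences}\label{sec:inf}

We finally show that admissibility also gives the partition theorems for infinite sequences. In \cite{F} such theorems are proved by applying the partition theorem repeatedly inside its own homogeneous sets. That method is not available with unrestricted substitution.

To see why, let $\vec k$ be nondecreasing and unbounded, and color a word according to whether $\vec k$ is constant on its domain. For a homogeneous sequence $\vec w$, the sequence $\vec k$ is nonconstant on every $\dom(w_n)$. So $k'_n=k_{\max H(w_n)}$ satisfies $k'_{n+2}>k'_n$. The words \eqref{eq:span} form a copy of the words dominated by $(k'_n)$, and for these the unrestricted theorem fails. We therefore work directly with the ultrafilters of Proposition~\ref{prop:pair}.

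Let $Y^\infty$ and $Z^\infty$ be the spaces of infinite orderly sequences in $Y$ and $Z$, with the product of the discrete topologies. Let $E^\infty_\Gamma(\vec w)$ and $EV^\infty_\Gamma(\vec w)$ be the sets of infinite orderly sequences in $E_\Gamma(\vec w)$ and $EV_\Gamma(\vec w)$.

\begin{thm}[\textsf{Partition theorem for infinite orderly sequences}]\label{thm:analytic}
Let $\Gamma$ be admissible, and let $\U\subseteq Z^\infty$ and $\V\subseteq Y^\infty$ be analytic. There is $\vec w\in Z^\infty$ such that $EV^\infty_\Gamma(\vec w)$ is contained in $\U$ or disjoint from it, and $E^\infty_\Gamma(\vec w)$ is contained in $\V$ or disjoint from it.
\end{thm}

\begin{proof}
We use the following theorem of Louveau \cite{L}; see also \cite[Chapter 7]{T}. Let $\mathcal D$ be a nonprincipal ultrafilter on $\nat$, and let $\mathcal X$ be an analytic set of strictly increasing sequences in $\nat$. Then there is a tree of finite increasing sequences, containing the empty one, in which the immediate successors of every node form a set in $\mathcal D$, and whose infinite branches lie all in $\mathcal X$ or all outside $\mathcal X$.

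Enumerate $Z$ so that $\max\dom$ is nondecreasing. Then $Z^\infty$ becomes a closed set of increasing sequences, and we apply Louveau's theorem to $\mu$ and $\U$. For a finite orderly sequence $\bt$ in $X$, let $U_\bt\subseteq Z$ be its set of successors if $\bt$ is in the resulting tree, and let $U_\bt=Z$ otherwise. Define $V_\bt\subseteq Y$ in the same way from $\nu$ and $\V$. The sets $U_\bt\cup V_\bt$ are large. For the sequence $\vec w$ given by Lemma~\ref{lem:build}, every member of $EV^\infty_\Gamma(\vec w)$ is a branch of the first tree, and every member of $E^\infty_\Gamma(\vec w)$ is a branch of the second.
\end{proof}

Every infinite orderly sequence has exactly one initial segment in each Schreier family \cite[Proposition 3.3]{F}. So Theorem~\ref{thm:analytic}, applied to clopen sets, also covers partitions of these families for every countable ordinal.

For a sequence $(x_n)$ in a commutative semigroup, let $[FS((x_n))]^\omega$ be the set of sequences $(\sum_{n\in F_i}x_n)_{i\in\nat}$, where $F_1<F_2<\cdots$ are nonempty finite subsets of $\nat$. Here $F<F'$ means $\max F<\min F'$.

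\begin{thm}[\textsf{Partition theorem for sequences in a semigroup}]\label{thm:semigroup}
The set $\Gamma$ is admissible if and only if the following holds. Let $(G,+)$ be a countable discrete commutative semigroup, let $y_{l,n}\in G$ for $l,n\in\nat$, and let $\U\subseteq G^\nat$ be analytic. Then there are finite sets $E_1<E_2<\cdots$, sets $\emptyset\ne H_n\subsetneq E_n$ and elements $\beta_n=\sum_{j\in E_n\setminus H_n}y_{a_j,j}$, with $a_j\in[k_j]$, such that
\[
\bigcup_{(\gamma_n)\in\Gamma^\nat}\Big[FS\Big(\big(\beta_n+\sum_{j\in H_n}y_{\gamma_n(j),j}\big)_{n\in\nat}\Big)\Big]^\omega
\]
is contained in $\U$ or disjoint from $\U$.
\end{thm}

\begin{proof}
Fix $\gamma_0\in\Gamma$, and define $g:Y\to G$ by $g(z)=\sum_{j\in\dom(z)}y_{z(j),j}$. Then $g(z\star z')=g(z)+g(z')$.

Let $\Gamma$ be admissible. The set $\V=\{(z_n)\in Y^\infty:(g(z_n))\in\U\}$ is analytic, so Theorem~\ref{thm:analytic} gives a sequence $\vec w$ for it. Replacing $w_n$ by $T_{\gamma_0}(w_{2n-1})\star w_{2n}$, we may assume that every $w_n$ has a constant letter. Put $E_n=\dom(w_n)$, $H_n=H(w_n)$, and $a_j=w_n(j)$ for $j\in E_n\setminus H_n$. The displayed union is the image of $E^\infty_\Gamma(\vec w)$ under $g$, as required.

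Conversely, let $c$ be a finite coloring of $Y$, and let $G$ be the free commutative semigroup on the symbols $y_{l,n}$. Then $g$ is injective, so $c$ extends to a finite coloring of $G$. Take $\U=\{(x_n):c(x_1)=c(x_2)\}$. The resulting data $E_n,H_n,a_j$ define a sequence $\vec w\in Z^\infty$. Two of the words $T_{\gamma_0}(w_n)$ have the same color, so the union meets $\U$ and is therefore contained in it. Hence $c(T_\gamma(w_n))=c(T_{\gamma_0}(w_{n+1}))$ for all $n$ and all $\gamma\in\Gamma$, and $\Gamma$ is admissible.
\end{proof}

\begin{remark}
Let $\vec k$ be any nondecreasing sequence. Take $\Gamma$ as in the proof of Corollary~\ref{cor:every} and pass to a subsequence as there. Applied to the subsemigroup generated by the $y_{l,n}$, Theorem~\ref{thm:semigroup} then gives \cite[Theorem 3.18]{F} for analytic rather than closed families, with the same alternative for all the functions $f$ of that theorem. If $\vec k$ satisfies part (i) of the Main Theorem, we may take $\Gamma=\Gtr$. The conclusion then holds simultaneously for all $f:\nat\to\nat$, with $y_{\min\{f(n),k_j\},j}$ in place of $y_{f(n),j}$.
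\end{remark}

\end{document}
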